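\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\renewcommand{\thepart}{\Roman{part}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Fun}{\mathrm{Fun}}
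\newcommand{\End}{\mathrm{End}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\cHom}{\mathcal{H}\!\mathit{om}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Ktop}{K_{\mathrm{top}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\tG}{\widetilde{G}}

\begin{document}

\title{A Torelli theorem for noncommutative abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the derived Torelli theorem of Orlov and Polishchuk from abelian varieties
to all Calabi--Yau categories of abelian type that occur inside the derived category of a
smooth complex projective variety. We also determine the autoequivalence groups of these categories.
No stability condition, $t$-structure, or deformation to a variety is assumed to exist.
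\end{abstract}

\maketitle

\section{Introduction}

Calabi--Yau categories arise as semiorthogonal components of derived categories of
varieties~\cite{Kuz19}, and they carry Hodge structures~\cite{Per22}.
The Torelli problem asks whether such a category can be recovered from its Hodge theory.
It is best known for noncommutative K3 surfaces~\cite{Huy17, MS19}.
Our goal is to solve it, in every dimension, for the categories modeled on abelian varieties.

\subsection{The theorem of Orlov and Polishchuk}
Let $A$ be a complex abelian variety. The abelian variety $G_A = A \times \widehat{A}$ acts on
$\Perf(A)$ by translations and by tensor products with line bundles. These two operations commute only
up to a fiber of the Poincar\'e bundle $\cP$. The discrepancy is recorded by the line bundle
\[
\cL_A = \pr_{14}^*\cP \otimes \pr_{32}^*\cP^{-1} \in \Pic(G_A \times G_A).
\]

\begin{theorem}[\cite{Pol96, Orl02}]
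\label{theorem-OP}
For abelian varieties $A$ and $B$, there is an equivalence $\Perf(A) \simeq \Perf(B)$ if and only if the pairs
$(G_A, \cL_A)$ and $(G_B, \cL_B)$ are isomorphic.
\end{theorem}

The equivalence is constructed from a semihomogeneous sheaf on $A \times B$, so the proof depends on
the varieties and not only on their categories.

\subsection{The noncommutative Torelli theorem}
We call a $\bC$-linear category $\cC$ \emph{geometric} if it is an admissible subcategory of $\Perf(X)$ for a smooth
projective variety $X$, and \emph{connected} if $\HH^{<0}(\cC) = 0$ and $\HH^0(\cC) = \bC$.
For $n \geq 1$, a \emph{CY$n$ category} is a connected geometric category whose Serre functor is
isomorphic to the shift $[n]$.

For such a category, let $G_{\cC}$ be the identity component of the group of autoequivalences.
Its tangent space is $\HH^1(\cC)$. We will see that $G_{\cC}$ is an abelian variety of dimension at most~$2n$.

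\begin{definition}
A \emph{noncommutative abelian variety} of dimension $n$ is a CY$n$ category $\cC$ with $\dim \HH^1(\cC) = 2n$.
\end{definition}

By Corollary~\ref{corollary-free}, it is equivalent to ask that $\cC$ have the Hochschild cohomology of an abelian $n$-fold.
Derived categories of abelian varieties, twisted or not, are examples, and the class is closed under tensor products.
Further deformations of abelian surfaces are studied in~\cite{BPPZ}.

Write $P_g$ for an autoequivalence representing $g \in G_{\cC}$. The lines $\Hom(P_hP_g, P_gP_h)$
form a line bundle $\cL_{\cC}$ on $G_{\cC} \times G_{\cC}$, which we call the \emph{commutator}.
Our main result is the following.

\begin{theorem}
\label{theorem-main}
Let $\cC$ and $\cC'$ be noncommutative abelian varieties. Let $f \colon G_{\cC} \to G_{\cC'}$ be an
isomorphism of abelian varieties with $(f \times f)^*\cL_{\cC'} \cong \cL_{\cC}$.
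Then there is an equivalence $F \colon \cC \to \cC'$ such that
\[
F P_g F^{-1} \cong P_{f(g)} \quad \text{for all } g \in G_{\cC}.
\]
\end{theorem}

The pair $(G_{\cC}, \cL_{\cC})$ is the same thing as the Hodge structure $H_1(G_{\cC}, \bZ)$ together with a symmetric
bilinear form, which turns out to be unimodular. It can also be read off from the cohomology of $\cC$.
The Hochschild homology $\HH_*(\cC)$ contains a lattice $L(\cC)$ coming from topological K-theory,
and $\HH^1(\cC)$ embeds in the endomorphisms of $\HH_*(\cC)$ by cap product.

\begin{theorem}
\label{theorem-lattice}
Two noncommutative abelian varieties $\cC$ and $\cC'$ are equivalent if and only if there is an isomorphism
of groups $L(\cC) \to L(\cC')$ whose complexification conjugates $\HH^1(\cC)$ onto $\HH^1(\cC')$.
\end{theorem}

In particular, a CY$n$ category having the invariants of an abelian $n$-fold $A$ is equivalent to $\Perf(A)$.
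Orlov's description of the autoequivalences of $\Perf(A)$ extends as well.

\begin{theorem}
\label{theorem-aut}
For a noncommutative abelian variety $\cC$, there is an exact sequence
\[
1 \to G_{\cC} \times \bZ \to \Aut(\cC) \to \Aut(G_{\cC}, \cL_{\cC}) \to 1,
\]
where $\bZ$ acts by shifts.
\end{theorem}

For $n = 2$ these results apply to every CY$2$ category with $\HH^1(\cC) \neq 0$ and $\dim \HH_0(\cC) \geq 3$,
because such a category is a noncommutative abelian surface (Corollary~\ref{corollary-CY2}).

The difficulty in Theorem~\ref{theorem-main} is that we know nothing about the objects of $\cC$.
We do not even know that $\cC$ has a nonzero object without negative self-extensions, so we cannot use
moduli spaces of objects of $\cC$. We work instead in the category of endofunctors, where
the identity is such an object. We show that this category is the twisted derived category of $G_{\cC}$, and
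deduce a form of Schur's lemma: an endofunctor commuting with $G_{\cC}$ is a sum of shifts of the identity.
Given $f$, we average an arbitrary functor $\cC \to \cC'$ over the graph of~$f$.
Schur's lemma and a separability argument then show that every indecomposable summand of the average is an equivalence.

\subsection{Further directions}
Our results fall short of a classification of CY$2$ categories. They say nothing when $\HH^1(\cC) = 0$, which includes the
K3 case. We also do not rule out the two numerical possibilities with $\dim \HH^1(\cC) \in \{1,2\}$ listed in
Corollary~\ref{corollary-CY2}, although we know no examples.
Finally, Theorem~\ref{theorem-main} is a uniqueness statement. We do not determine which pairs $(G, \cL)$ occur.

\subsection{Related work}
Polishchuk~\cite{Pol96} introduced the view of $\Perf(A)$, and of its twisted forms, as the Schr\"odinger
representation of a Heisenberg groupoid. From this perspective Theorem~\ref{theorem-main} is a Stone--von Neumann theorem
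in which no Lagrangian subgroup is given.
The identification of $G_A$ with the identity component of the autoequivalence group is a case of a theorem of Rouquier~\cite{Rou11}.
The Clifford action in \S\ref{section-commutator} was described for abelian varieties by Golyshev--Lunts--Orlov~\cite{GLO01}.
The idea of combining a Hochschild operator with its complex conjugate appears in Abuaf's work on Hodge numbers~\cite{Abu26}.

For the K3 categories of cubic fourfolds, generic Torelli statements were obtained by Addington--Thomas~\cite{AT14} and
Huybrechts~\cite{Huy17}, by deforming equivalences from the commutative case. We use no deformation theory of this kind.

\subsection{Organization of the paper}
Part~\ref{part-I} treats arbitrary CY$n$ categories. We collect background in \S\ref{section-background}, and
prove in \S\ref{section-commutator} that $G_{\cC}$ is an abelian variety with nondegenerate commutator.
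Part~\ref{part-II} treats noncommutative abelian varieties. We describe their endofunctors in \S\ref{section-schur}, and
prove the three theorems above in \S\ref{section-torelli}.

\subsection{Conventions}
We work over $\bC$. Categories are small, idempotent-complete, $\bC$-linear stable $\infty$-categories, and all functors are derived.
We write $\End(\cC) = \Fun(\cC, \cC)$, and denote the right adjoint of a functor $F$ by $F^!$.
The dual of an abelian variety $G$ is $\widehat{G}$, and its group law is $m$.

\part{Autoequivalences of Calabi--Yau categories}
\label{part-I}

\section{Geometric categories}
\label{section-background}

This section fixes the language we use. Families of functors are discussed in \S\ref{subsection-families},
Hochschild invariants and their integral structure in \S\ref{subsection-HH}--\ref{subsection-lattice},
and the group of autoequivalences in \S\ref{subsection-group}.

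\subsection{Families of functors}
\label{subsection-families}
We need the following facts from \cite[Lemmas 3.15, 4.8, 4.13, and 4.15]{Per19}.
A geometric category $\cC$ is smooth and proper, and is dualizable with dual $\cC^{\op}$.
Every functor between geometric categories has both adjoints.
If $\cC \subset \Perf(X)$ and $\cD \subset \Perf(Y)$ are admissible, then so is
\[
\Fun(\cC, \cD) \simeq \cC^{\op} \otimes \cD \subset \Perf(X \times Y),
\]
and this remains true after tensoring with $\Perf(S)$ for a scheme $S$.
By properness, the Krull--Schmidt theorem holds in every geometric category.

A \emph{family of functors} from $\cC$ to $\cD$ over $S$ is an object $P$ of $\Perf(S) \otimes \Fun(\cC, \cD)$.
Equivalently, it is a functor $\cC \to \Perf(S) \otimes \cD$, or an $S$-linear functor between the base changes of $\cC$ and $\cD$.
We often name a family by its fibers. For instance, if $\cC = \cD$ then $P_xP_y$ denotes the family over
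$S \times S$ obtained by composing the two pullbacks of $P$.

\subsection{Hochschild invariants}
\label{subsection-HH}
Hochschild cohomology is the algebra $\HH^*(\cC) = \Ext^*(\id, \id)$, computed in $\End(\cC)$.
Hochschild homology is functorial in $\cC$, and is a module over $\HH^*(\cC)$ by cap product.
For geometric categories both satisfy the K\"unneth formula.

\begin{lemma}
\label{lemma-CY}
Let $\cC$ be a CY$n$ category.
\begin{enumerate}
\item \label{CY-end} $\End(\cC)$ is a CY$(2n)$ category, and its only admissible subcategories are $0$ and itself.
\item \label{CY-duality} The product $\HH^i(\cC) \times \HH^{2n-i}(\cC) \to \HH^{2n}(\cC) \cong \bC$ is a perfect pairing.
\item \label{CY-free} $\HH_*(\cC)$ is a free $\HH^*(\cC)$-module on one generator $\sigma \in \HH_n(\cC)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The category $\cC^{\op} \otimes \cC$ has Serre functor $[2n]$, and is connected by the K\"unneth formula.
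By Serre duality any semiorthogonal decomposition of it is orthogonal, and so is defined by an idempotent of $\HH^0$.
This proves~\eqref{CY-end}. Part~\eqref{CY-duality} is Serre duality for the object $\id \in \End(\cC)$.
For~\eqref{CY-free}, recall that $\HH_j(\cC) = \Ext^{-j}(\mathrm{S}_{\cC}^{-1}, \id)$, where $\mathrm{S}_{\cC}$ is the Serre functor,
and that cap product is given by composition.
\end{proof}

For a smooth affine variety $U$ we identify $\HH_j(\Perf(U))$ with $\Omega^j(U)$.

\begin{lemma}
\label{lemma-cap}
Let $P$ be a family of endofunctors of a geometric category $\cC$ over a smooth affine variety $U$, with $P_u \cong \id$ for some $u \in U$.
Let $\kappa(\xi) \in \HH^1(\cC)$ be the Kodaira--Spencer class of $\xi \in T_uU$. Then the composition
\[
\HH_j(\cC) \xrightarrow{\,P_*\,} \bigoplus_i \Omega^i(U) \otimes \HH_{j-i}(\cC)
\to \Omega^1(U) \otimes \HH_{j-1}(\cC) \xrightarrow{\,\xi\,} \HH_{j-1}(\cC)
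\]
is cap product with $\kappa(\xi)$, up to sign.
\end{lemma}

\begin{proof}
Choose dg models, and regard $\cC$ as a bimodule over $\cO(U) \otimes \cC$ by evaluation at $u$.
The derivation $\xi \otimes \id$ defines a class $\partial \in \HH^1(\cO(U) \otimes \cC, \cC)$.
The composition of the last two arrows is cap product with $\partial$, followed by evaluation at $u$.
As cap product is natural, the whole composition is cap product with $P^*\partial \in \HH^1(\cC)$.
This is the class of the first order deformation of $P_u$ in the direction $\xi$.
\end{proof}

\subsection{The integral structure}
\label{subsection-lattice}
For a smooth projective variety $X$, the Hochschild--Kostant--Rosenberg isomorphism, twisted by $\sqrt{\mathrm{td}_X}$, identifies
\[
\HH_j(\Perf(X)) \cong \bigoplus_{p-q=j} H^{p,q}(X).
\]
This is compatible with the K\"unneth formula. Under it a Fourier--Mukai functor acts by the correspondence given
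by the Mukai vector of its kernel \cite[Theorem 1.2]{MS09}. We normalize the powers of $2\pi i$ so that Mukai vectors are rational classes.
Let $L(X) \subset H^*(X, \bC)$ be the image of $\Ktop^0(X) \oplus \Ktop^1(X)$ under the Mukai vector.
By the Riemann--Roch theorem in topological K-theory, Fourier--Mukai functors preserve these lattices, cf.\ \cite[\S2]{AT14}.

If $\cC \subset \Perf(X)$ is admissible, then $\HH_*(\cC)$ is the image of the projection functor, hence a rational subspace of $H^*(X, \bC)$.
We set
\[
L(\cC) = \HH_*(\cC) \cap L(X).
\]
Thus $\HH_*(\cC) = L(\cC) \otimes \bC$, and complex conjugation exchanges $\HH_j(\cC)$ and $\HH_{-j}(\cC)$.
Every functor between geometric categories respects the lattices, and so commutes with conjugation.
In particular, $L(\cC)$ does not depend on $X$.

\subsection{The group of autoequivalences}
\label{subsection-group}
Let $\cC$ be connected and geometric. By To\"en--Vaqui\'e \cite[Corollary 3.24]{TV07}, families of autoequivalences of $\cC$
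form an algebraic stack, which is a $\bG_m$-gerbe over a group scheme $\Aut(\cC)$ locally of finite type.
The identity component $G = G_{\cC}$ is a smooth connected algebraic group, and the Kodaira--Spencer map identifies $T_0G$ with $\HH^1(\cC)$.

Let $\cG \to G$ be the restricted gerbe and $\alpha \in H^2(G, \bG_m)$ its class.
A morphism $S \to G$ is represented by a family exactly when it kills $\alpha$.
Two representing families differ by a line bundle on $S$, and the automorphism group of either is $\cO(S)^{\times}$.
We use two cases where a family exists.
\begin{itemize}
\item[--] $S$ is a smooth curve, by Tsen's theorem.
\item[--] $S$ is an abelian variety, and we precompose with multiplication by a suitable $N \geq 1$.
Indeed, the pullback of $\alpha$ is torsion, so it comes from $H^2(S, \mu_N)$ for some $N$, and $[N]^*$ kills this group.
\end{itemize}

Sending $P$ to the functor $K \mapsto PKP^{-1}$ defines a morphism from $\cG$ to the stack of autoequivalences of $\End(\cC)$.
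It is trivial on scalar automorphisms, so it factors through $G$. We obtain a family $\Ad$ of autoequivalences of $\End(\cC)$ over $G$ itself,
with $\Ad_g \Ad_h \cong \Ad_{gh}$ over $G \times G$.

\begin{definition}
An endofunctor $K \in \End(\cC)$ is \emph{central} if $\Ad(K) \cong \cO_G \boxtimes K$ in $\Perf(G) \otimes \End(\cC)$.
\end{definition}

Let $\Gamma$ be an abelian variety with a homomorphism to $G$.
\'Etale locally on $\Gamma \times \Gamma$ the families $P_hP_g$ and $P_gP_h$ exist and are isomorphic.
Scalar automorphisms of $P_g$ and $P_h$ act trivially on $\Hom(P_hP_g, P_gP_h)$.
Hence these lines glue to a line bundle $\cL$ on $\Gamma \times \Gamma$, the \emph{commutator}, and
\begin{equation}
\label{eq-commutator}
P_gP_h \cong \cL_{g,h} \otimes P_hP_g
\end{equation}
for any representing families. The bundle $\cL$ is trivial on $0 \times \Gamma$ and $\Gamma \times 0$, and exchanging the factors replaces it by its inverse.

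\section{The commutator}
\label{section-commutator}

Throughout this section $\cC$ is a CY$n$ category and $G = G_{\cC}$.
We prove in \S\ref{subsection-proper} that $G$ is an abelian variety, and in \S\ref{subsection-clifford} that its commutator is nondegenerate.
In \S\ref{subsection-central} we draw consequences for central functors.

\subsection{Properness}
\label{subsection-proper}

\begin{proposition}
The group $G$ is an abelian variety.
\end{proposition}

\begin{proof}
If not, then by Chevalley's theorem $G$ has a subgroup $U$ isomorphic to $\bG_a$ or $\bG_m$.
It is represented by a family
\[
P \in \Perf(U) \otimes \End(\cC) \subset \Perf(U \times X \times X).
\]
As $X$ is smooth, $P$ extends to a perfect complex on $\bP^1 \times X \times X$.
Projecting to $\Perf(\bP^1) \otimes \End(\cC)$ extends $P$ to a family of endofunctors over $\bP^1$.
Since $\HH_1(\Perf(\bP^1)) = 0$, the $\Omega^1(U)$-component of $P_*$ vanishes.
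By Lemma~\ref{lemma-cap}, the line $T_0U \subset \HH^1(\cC)$ acts by zero on $\HH_*(\cC)$.
This contradicts Lemma~\ref{lemma-CY}\eqref{CY-free}.
\end{proof}

The commutator $\cL = \cL_{\cC}$ on $G \times G$ is therefore defined.
It is the pullback of the Poincar\'e bundle along $\id \times \varphi$, for the homomorphism
\[
\varphi \colon G \to \widehat{G}, \qquad h \mapsto \cL|_{G \times h}.
\]
It is determined by its first Chern class, which lies in $H^1(G, \bZ) \otimes H^1(G, \bZ)$.
We regard this class as a bilinear form $Q$ on $H_1(G, \bZ)$. The form $Q$ is symmetric.
It is nondegenerate exactly when $\varphi$ is an isogeny, and unimodular exactly when $\varphi$ is an isomorphism.

\subsection{The Clifford action}
\label{subsection-clifford}
Choose an isogeny $\tG \to G$ represented by a family $P$, and use it to identify the rational cohomology of $\tG$ and $G$.
We get a map
\[
P_* \colon \HH_*(\cC) \to H^*(G, \bC) \otimes \HH_*(\cC)
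\]
which commutes with complex conjugation. Its $H^0$-component is the identity, as we see by restricting to the origin.
Pairing the $H^1$-component with $u \in H_1(G, \bC)$ defines an operator $\rho(u)$ on $\HH_*(\cC)$, and
$\rho(\bar u)$ is the conjugate of $\rho(u)$.

Write $H_1(G, \bC) = T \oplus \overline{T}$, where $T = T_0G = \HH^1(\cC)$ is the annihilator of $H^{0,1}(G)$.
Apply Lemma~\ref{lemma-cap} to an affine neighborhood of the origin of $\tG$.
It shows that for $\xi \in T$ the operator $\rho(\xi)$ is cap product with $\xi$, up to a universal nonzero constant.
So $\rho(\xi)$ lowers the Hochschild degree by one, and $\rho(\bar\xi)$ raises it by one.

\begin{lemma}
\label{lemma-clifford}
For $u, w \in H_1(G, \bC)$ we have $\rho(u)\rho(w) + \rho(w)\rho(u) = -Q(u,w) \cdot \id$.
\end{lemma}

\begin{proof}
Let $(e_a)$ be a basis of $H^1(G, \bC)$. Write the $H^1$-component of $P_*$ as $\sum e_a \otimes \rho_a$, and write
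$c_1(\cL) = \sum Q_{ab} \, e_a \otimes e_b$. Consider the maps on Hochschild homology induced by the families $P_yP_x$ and $P_xP_y$
over $\tG \times \tG$. Their components in $H^1 \otimes H^1$ are
\[
\sum e_a \otimes e_b \otimes \rho_b\rho_a \qquad \text{and} \qquad -\sum e_a \otimes e_b \otimes \rho_a\rho_b,
\]
the sign coming from the exchange of two odd classes.
By~\eqref{eq-commutator} the second map is the first multiplied by $\mathrm{ch}(\cL)$.
Hence $-\rho_a\rho_b = \rho_b\rho_a + Q_{ab}$.
\end{proof}

\begin{proposition}
\label{proposition-isogeny}
The homomorphism $\varphi$ is an isogeny.
\end{proposition}

\begin{proof}
Let $\xi \in T$ be tangent to $\ker\varphi$. Then $\xi$ and $\bar\xi$ lie in the radical of $Q$.
By Lemma~\ref{lemma-CY}\eqref{CY-free} we have $\HH_{n+1}(\cC) = 0$ and $\HH_{n-1}(\cC) = \rho(T)\sigma$.
Thus $\rho(\bar\xi)$ kills $\sigma$. It anticommutes with $\rho(T)$ by Lemma~\ref{lemma-clifford}, so it also kills $\HH_{n-1}(\cC)$.
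Conjugating, we find that $\rho(\xi)$ kills
\[
\HH_{1-n}(\cC) = \HH^{2n-1}(\cC) \cdot \sigma.
\]
Therefore $\xi \cdot \HH^{2n-1}(\cC) = 0$, and $\xi = 0$ by Lemma~\ref{lemma-CY}\eqref{CY-duality}.
\end{proof}

\subsection{Central functors}
\label{subsection-central}
Let $U \to G$ be a surjective \'etale morphism of finite type represented by a family $P$.
For $K \in \End(\cC)$, consider the perfect complex
\[
\cM_K = \cHom_U(\cO_U \boxtimes K, P) \in \Perf(U),
\]
whose derived fiber at a point over $h \in G$ has cohomology $\Ext^*(K, P_h)$.
The functor $\RG(U, - \otimes P)$ takes the skyscraper sheaf at this point to $P_h$.
It therefore induces a homomorphism of algebras
\begin{equation}
\label{eq-exterior}
\textstyle\bigwedge^* T_hG \to \Ext^*(P_h, P_h),
\end{equation}
which in degree one is the Kodaira--Spencer isomorphism.

\begin{lemma}
\label{lemma-support}
Let $K$ be central. Then $\cM_K$ is a finite direct sum of shifts of skyscraper sheaves at points over $\ker\varphi$.
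Consequently $\Ext^*(K, P_h)$ vanishes for $h \notin \ker\varphi$, and for every $h$ it is a free graded module over $\bigwedge^* T_hG$.
\end{lemma}

\begin{proof}
Let $p \colon G \times U \to U$ be the projection.
Over $G \times U$ we have $\Ad_g(K) \cong K$ by assumption, and $\Ad_g(P_h) \cong \cL_{g,h} \otimes P_h$ by~\eqref{eq-commutator}.
Since $\Ad$ is a family of equivalences, it follows that $p^*\cM_K \cong \cL \otimes p^*\cM_K$.

Let $b = \dim G$. The pushforward of the Poincar\'e bundle to $\widehat{G}$ is $\cO_0[-b]$.
As $\varphi$ is \'etale, $p_*\cL \cong \cO_Z[-b]$, where $Z \subset U$ is the preimage of $\ker\varphi$, a finite reduced scheme.
The projection formula gives
\[
\RG(G, \cO_G) \otimes \cM_K \cong \cO_Z[-b] \otimes \cM_K.
\]
The right side is a finite sum of shifted skyscraper sheaves on $Z$, hence so is its summand $\cM_K$.
For the last claim, note that for $z \in Z$ the cohomology of $\cO_z \otimes \cO_z$ is free of rank one over $\Ext^*(\cO_z, \cO_z)$,
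acting through either factor.
\end{proof}

\begin{corollary}
\label{corollary-free}
The algebra $\HH^*(\cC)$ is a free module over $\bigwedge^* \HH^1(\cC)$.
In particular $\dim \HH^1(\cC) \leq 2n$, and if equality holds then $\HH^*(\cC) = \bigwedge^* \HH^1(\cC)$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lemma-support} with $K = \id$ and $h = 0$, and recall that $\HH^*(\cC)$ lies in degrees $0$ to $2n$.
\end{proof}

\begin{corollary}
\label{corollary-CY2}
Let $\cC$ be a CY$2$ category with $\HH^1(\cC) \neq 0$. Then the Poincar\'e polynomial of $\HH^*(\cC)$ is one of
\[
(1+t)^4, \qquad (1+t)^2(1+t^2), \qquad (1+t)(1+t^3).
\]
If $\dim \HH_0(\cC) \geq 3$, then $\cC$ is a noncommutative abelian surface.
\end{corollary}

\begin{proof}
Let $b = \dim \HH^1(\cC)$. By Corollary~\ref{corollary-free} and Lemma~\ref{lemma-CY}\eqref{CY-duality}, the polynomial is
$(1+t)^b r(t)$, where $r$ is palindromic of degree $4-b$, with constant term $1$ and no linear term.
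This gives the list. The last claim follows because $\HH_0(\cC) \cong \HH^2(\cC)$.
\end{proof}

\part{Noncommutative abelian varieties}
\label{part-II}

\section{The category of endofunctors}
\label{section-schur}

In this section $\cC \subset \Perf(X)$ is a noncommutative abelian variety of dimension $n$, so that $G = G_{\cC}$ has dimension $2n$.
We identify $\End(\cC)$ in \S\ref{subsection-end} and prove Schur's lemma in \S\ref{subsection-schur}.

\subsection{Endofunctors as twisted sheaves}
\label{subsection-end}

\begin{lemma}
\label{lemma-orthogonal}
If $g, h \in G$ are distinct, then $\Ext^*(P_g, P_h) = 0$.
\end{lemma}

\begin{proof}
We may assume $g = 0$. Suppose $\Ext^*(\id, P_h) \neq 0$. By Lemma~\ref{lemma-support} we have $h \in \ker\varphi$, so $h$ has finite order.
Let $\tau \in \Ext^{2n}(P_h, P_h)$ be the image under~\eqref{eq-exterior} of a generator of $\bigwedge^{2n}T_hG$.
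By the freeness in Lemma~\ref{lemma-support}, there is a class $u \in \Ext^j(\id, P_h)$ with $\tau u \neq 0$.
The Serre functor of $\End(\cC)$ is $[2n]$, so there is a class $w \in \Ext^{-j}(P_h, \id)$ with $\tau u w \neq 0$.
Then $uw$ is a nonzero element of $\Hom(P_h, P_h) = \bC$.
Hence $P_h[j]$ is a summand of the indecomposable object $\id$, and $P_h \cong [-j]$.
Because $\HH^*(\cC)$ is bounded, a nonzero shift has infinite order. So $j = 0$ and $h = 0$.
\end{proof}

The universal family over the gerbe $\cG$ is an $\alpha$-twisted perfect complex on $G \times X \times X$.
It is the kernel of a functor
\[
\Phi \colon \Perf(G, \alpha^{-1}) \to \End(\cC) \subset \Perf(X \times X), \qquad \Phi(\cO_g) = P_g.
\]

\begin{proposition}
\label{proposition-end}
The functor $\Phi$ is an equivalence onto $\End(\cC)$, and $\varphi$ is an isomorphism.
\end{proposition}

\begin{proof}
We use the twisted Bondal--Orlov criterion \cite[Theorem 3.2.1]{Cal00}. It says that $\Phi$ is fully faithful provided
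$\Hom(P_g, P_g) = \bC$ for all $g$, and $\Ext^i(P_g, P_h) = 0$ unless $g = h$ and $0 \leq i \leq \dim G$.
These conditions hold by Lemma~\ref{lemma-orthogonal}, because $\Ext^*(P_g, P_g) \cong \HH^*(\cC)$.
The image of $\Phi$ is a nonzero admissible subcategory, so it is all of $\End(\cC)$ by Lemma~\ref{lemma-CY}\eqref{CY-end}.

Let $h \in \ker\varphi$. Then $\cL$ is trivial on $G \times h$, hence also on $h \times G$.
By~\eqref{eq-commutator}, the functor $\Ad_h$ fixes the kernel of $\Phi$. Thus $\Ad_h \circ \Phi \cong \Phi$, and $\Ad_h$ is isomorphic to the identity of $\End(\cC)$.
On the other hand, $\Ad_h$ acts on $\cC^{\op} \otimes \cC$ factor by factor, so the K\"unneth formula gives
\[
\Ext^*(\id, \Ad_h) \cong \Ext^*(\id, P_{-h}) \otimes \Ext^*(\id, P_h).
\]
Lemma~\ref{lemma-orthogonal} now forces $h = 0$. So the isogeny $\varphi$ is injective.
\end{proof}

\subsection{Schur's lemma}
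\label{subsection-schur}
Call an endofunctor \emph{scalar} if it is a finite direct sum of shifts of the identity.
By the Krull--Schmidt theorem, a summand of a scalar functor is scalar.

\begin{proposition}
\label{proposition-schur}
Every central endofunctor of a noncommutative abelian variety is scalar.
\end{proposition}

\begin{proof}
Let $K$ be central, and write $K = \Phi(\cK)$. Since $\Phi$ is fully faithful, $\cM_K$ is the dual of the pullback of $\cK$ to $U$.
By Lemma~\ref{lemma-support} and Proposition~\ref{proposition-end}, it is a sum of shifted skyscraper sheaves at points over $0 \in G$.
As $U \to G$ is \'etale and surjective, $\cK$ is a finite sum of shifts of $\cO_0$. Finally $\Phi(\cO_0) = \id$.
\end{proof}

\section{The Torelli theorem}
\label{section-torelli}

The proof of Theorem~\ref{theorem-main} rests on two lemmas that hold for all connected geometric categories.
The first, in \S\ref{subsection-average}, produces invariant objects. The second, in \S\ref{subsection-recognition}, recognizes equivalences.
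We prove the theorems of the introduction in \S\ref{subsection-proof-main}--\ref{subsection-proof-lattice}.

\subsection{Invariant objects}
\label{subsection-average}

\begin{lemma}
\label{lemma-average}
Let $\cD$ be a connected geometric category, $\Gamma$ an abelian variety, and $\Gamma \to G_{\cD}$ a homomorphism whose commutator is trivial.
Then there exist a representing family $R$ over $\Gamma$ and a nonzero object $F \in \cD$ such that $R(F) \cong \cO_{\Gamma} \boxtimes F$.
\end{lemma}

\begin{proof}
We first construct a multiplicative family over an isogenous abelian variety, then descend it, and finally average.

Choose an isogeny $\pi \colon \widetilde{\Gamma} \to \Gamma$ such that there is a representing family $P$ over $\widetilde{\Gamma}$.
We have $P_xP_y \cong B_{x,y} \otimes P_{x+y}$ for a line bundle $B$ on $\widetilde{\Gamma} \times \widetilde{\Gamma}$ which is trivial on both axes.
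Since the commutator is trivial, $B$ is invariant under exchange of the factors.
So the homomorphism from $\widetilde{\Gamma}$ to its dual defined by $B$ is symmetric, and by \cite[Theorem 2.5.5]{BL04}
\[
B \cong m^*M \otimes \pr_1^*M^{-1} \otimes \pr_2^*M^{-1}
\]
for a line bundle $M$. Replacing $P$ by $M \otimes P$, we obtain an isomorphism of families
\[
\mu_{x,y} \colon P_xP_y \xrightarrow{\sim} P_{x+y}.
\]
The two resulting isomorphisms $P_xP_yP_z \to P_{x+y+z}$ differ by an invertible function on $\widetilde{\Gamma}^3$, that is, by a constant.
They agree at the origin, where $P_0 \cong \id$ and $\mu_{0,0}$ is a scalar. Hence $\mu$ is associative.

For each $t \in \ker\pi$, choose an isomorphism $P_t \cong \id$. The maps $\mu_{s,t}$ for $s, t \in \ker\pi$ then become scalars,
which form a $2$-cocycle. We claim that it is symmetric.
The isomorphism $\mu_{x,y}^{-1}\mu_{y,x}$ is a section of the pullback of the commutator along $\pi \times \pi$.
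The commutator is trivial and $\widetilde{\Gamma}$ is proper and connected, so this section is pulled back from $\Gamma \times \Gamma$.
Its value $\mu_{s,t}^{-1}\mu_{t,s}$ at $(s,t)$ therefore equals its value at $(0,0)$, which is $1$. This proves the claim.

A symmetric $2$-cocycle on an abelian group with values in the divisible group $\bC^{\times}$ is a coboundary.
So we may rescale the chosen isomorphisms to arrange that $\mu_{s,t} = 1$ for all $s, t \in \ker\pi$.
By associativity the maps
\[
P_x \cong P_tP_x \xrightarrow{\, \mu_{t,x} \,} P_{t+x}
\]
then form a descent datum along $\pi$. Families of autoequivalences form a stack, so $P \cong \pi^*R$ for a representing family $R$ over $\Gamma$.
The line bundle relating $R_gR_h$ to $R_{g+h}$ is trivial on both axes and becomes trivial after pullback along $\pi \times \pi$.
Since $\Hom(\Gamma, \widehat{\Gamma})$ is torsion-free, it is trivial. Thus
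\begin{equation}
\label{eq-multiplicative}
R_gR_h \cong R_{g+h} \quad \text{over } \Gamma \times \Gamma.
\end{equation}

Take any nonzero $E \in \cD$. Then $R(E) \in \Perf(\Gamma) \otimes \cD$ is nonzero.
By Mukai's equivalence~\cite{Muk81}, its Fourier transform in $\Perf(\widehat{\Gamma}) \otimes \cD$ is nonzero, and so has a nonzero fiber.
That is, $\RG(\Gamma, N \otimes R(E)) \neq 0$ for some $N \in \Pic^0(\Gamma)$.
As $m^*N \cong N \boxtimes N$, we may replace $R$ by $N \otimes R$ without affecting~\eqref{eq-multiplicative}.
Then $F = \RG(\Gamma, R(E))$ is nonzero, and by~\eqref{eq-multiplicative} and flat base change
\[
R(F) \cong \pr_{1*}m^*R(E) \cong \cO_{\Gamma} \boxtimes F. \qedhere
\]
\end{proof}

\subsection{Recognizing equivalences}
\label{subsection-recognition}

\begin{lemma}
\label{lemma-recognition}
Let $\cC$ and $\cC'$ be connected geometric categories, and let $F$ be an indecomposable object of $\Fun(\cC, \cC')$.
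If $F^!F$ and $FF^!$ are scalar, then $F$ is an equivalence.
\end{lemma}

\begin{proof}
The finite-dimensional algebra $\Lambda = \Ext^*(F, F)$ is local with residue field $\bC$.
Indeed, as $F$ is indecomposable, the noninvertible homogeneous elements of $\Lambda$ span an ideal.
This ideal contains all homogeneous elements of nonzero degree, since they are nilpotent, and it meets the local algebra $\Lambda^0$ in its radical.
So it has codimension one and is spanned by nilpotent elements, hence is nilpotent.

\emph{Step 1: the counit $\epsilon \colon FF^! \to \id$ has a section.}
Write $FF^!$ as a sum of shifts of the identity. The components of $\epsilon$ are then homogeneous elements of $\HH^*(\cC')$.
If none were a nonzero element of $\HH^0(\cC') = \bC$, all components of $\epsilon F \colon FF^!F \to F$ would lie in the radical of $\Lambda$.
This is impossible, because $\epsilon F$ has a section by the triangle identity.
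So some component of $\epsilon$ is invertible, and there is a map $s \colon \id \to FF^!$ with $\epsilon s = 1$.

\emph{Step 2: the unit $\id \to F^!F$ is an isomorphism.}
Let $A = F^!F$. This is a monad with multiplication $\nu = F^!\epsilon F$. The map $\delta = F^!sF \colon A \to AA$ satisfies
\begin{equation}
\label{eq-separable}
\nu \circ \delta = 1 \qquad \text{and} \qquad (\nu A) \circ (A\delta) = \delta \circ \nu = (A\nu) \circ (\delta A),
\end{equation}
the last three maps being equal to $F^!(s\epsilon)F$.

Let $H = \HH^*(\cC)$. For $K, K' \in \End(\cC)$, horizontal composition gives a map
\[
\Ext^*(\id, K) \otimes_H \Ext^*(\id, K') \to \Ext^*(\id, KK').
\]
It is an isomorphism when $K$ is a shift of the identity, and so whenever $K$ is scalar.
By adjunction $\Ext^*(\id, A) \cong \Lambda$, and the product induced by $\nu$ is composition in $\Lambda$, up to the order of the factors.
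Thus~\eqref{eq-separable} says that the multiplication $\Lambda \otimes_H \Lambda \to \Lambda$ has a section as a map of $\Lambda$-bimodules.

The image of $H$ in $\Lambda$ is graded central, so $\overline{\Lambda} = \Lambda / H^{>0}\Lambda$ is a quotient algebra.
Its multiplication $\overline{\Lambda} \otimes_{\bC} \overline{\Lambda} \to \overline{\Lambda}$ also has a bimodule section.
So $\overline{\Lambda}$ is separable, hence semisimple. Its dimension is the number of indecomposable summands of $A$, which is positive.
As $\Lambda$ is local, we conclude that $\overline{\Lambda} = \bC$.
Therefore $A$ is a single shift of the identity, and the unit generates the free $H$-module $\Ext^*(\id, A)$.
This proves Step 2.

By Step 2 the functor $F$ is fully faithful. By Step 1 every object of $\cC'$ is a summand of an object in its image.
Since $\cC$ is idempotent-complete, $F$ is an equivalence.
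\end{proof}

\subsection{Proof of Theorem~\ref{theorem-main}}
\label{subsection-proof-main}
Let $G = G_{\cC}$ and $\cD = \Fun(\cC, \cC') \simeq \cC^{\op} \otimes \cC'$.
The category $\cD$ is connected and geometric. The formula
\[
E \mapsto P_{f(g)} \circ E \circ P_g^{-1}
\]
defines a homomorphism $G \to G_{\cD}$. Its commutator is the tensor product of the commutators of the actions on the two factors.
The action on $\cC'$ contributes $(f \times f)^*\cL_{\cC'}$. The action on $\cC^{\op}$ contributes the line bundle with fibers
\[
\Hom\bigl((P_hP_g)^{-1}, (P_gP_h)^{-1}\bigr) \cong \Hom(P_gP_h, P_hP_g),
\]
which is $\cL_{\cC}^{-1}$. So by hypothesis the commutator is trivial.
Lemma~\ref{lemma-average} gives a representing family $R$ over $G$ and a nonzero functor $F \colon \cC \to \cC'$ with
\begin{equation}
\label{eq-invariant}
R(F) \cong \cO_G \boxtimes F.
\end{equation}

We claim that there are isomorphisms of families over $G$
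\begin{equation}
\label{eq-adjoint-families}
R(F)^! R(F) \cong \Ad(F^!F), \qquad R(F) R(F)^! \cong f^*\Ad(FF^!).
\end{equation}
Pull back to the fiber product over $G$ of the gerbes $\cG_{\cC}$ and $f^*\cG_{\cC'}$.
There the families $P_g$ and $P_{f(g)}$ both exist, and $R(F)$ is $P_{f(g)}FP_g^{-1}$ tensored with a line bundle.
The line bundle cancels in each composition, which gives the isomorphisms over the fiber product.
Pullback along a $\bG_m^2$-gerbe is fully faithful, so the claim follows.

By~\eqref{eq-invariant} and~\eqref{eq-adjoint-families}, the functors $F^!F$ and $FF^!$ are central.
By Proposition~\ref{proposition-schur} they are scalar.
Let $F_0$ be an indecomposable summand of $F$. Then $F_0^!F_0$ and $F_0F_0^!$ are summands of scalar functors, hence scalar.
By Lemma~\ref{lemma-recognition}, $F_0$ is an equivalence.

Finally, \eqref{eq-invariant} shows that $G(\bC)$ permutes the finitely many isomorphism classes of indecomposable summands of $F$.
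A divisible group acts trivially on a finite set. Hence $P_{f(g)}F_0P_g^{-1} \cong F_0$ for all $g$, and $F_0$ is the required equivalence. \qed

\subsection{Proof of Theorem~\ref{theorem-aut}}
An autoequivalence acts on $G = G_{\cC}$ by conjugation and preserves $\cL = \cL_{\cC}$.
The resulting map $\Aut(\cC) \to \Aut(G, \cL)$ is surjective by Theorem~\ref{theorem-main}.
The map $G \times \bZ \to \Aut(\cC)$ lands in its kernel, and is injective by Lemma~\ref{lemma-orthogonal} and the boundedness of $\HH^*(\cC)$.

Let $F$ lie in the kernel. The families $\Ad(F)$ and $\cO_G \boxtimes F$ represent the same morphism $G \to \Aut(\cC)$, so
$\Ad(F) \cong N \boxtimes F$ for a line bundle $N$. The relation $\Ad_g\Ad_h \cong \Ad_{g+h}$ gives $m^*N \cong N \boxtimes N$, so $N \in \Pic^0(G)$.
By Proposition~\ref{proposition-end} we have $N \cong \varphi(h)$ for some $h \in G$, and $\Ad(P_h) \cong N \boxtimes P_h$ by~\eqref{eq-commutator}.
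Hence $FP_h^{-1}$ is central. By Proposition~\ref{proposition-schur} it is scalar, and being an equivalence it is a shift. \qed

\subsection{Proof of Theorem~\ref{theorem-lattice}}
\label{subsection-proof-lattice}
An equivalence induces an isomorphism of the required kind by \S\ref{subsection-lattice}.
For the converse, we show how to recover $(G_{\cC}, \cL_{\cC})$ from $L(\cC)$ and the action of $\HH^1(\cC)$.

By Proposition~\ref{proposition-end} the form $Q$ is unimodular. So by Lemma~\ref{lemma-clifford} the map $\rho$ is injective.
Its image is the space of operators
\[
W = \HH^1(\cC) \oplus \overline{\HH^1(\cC)}.
\]

\begin{lemma}
\label{lemma-integral}
A class $u \in H_1(G, \bC)$ is integral if and only if $\rho(u)$ preserves $L(\cC)$.
\end{lemma}

\begin{proof}
Choose a smooth curve $C \subset G$ which is a complete intersection of ample divisors, so that $H_1(C, \bZ) \to H_1(G, \bZ)$ is surjective.
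Let $P^C$ be a family representing $C \to G$.
On the preimage of $C$ in $\tG$, it differs by a line bundle from the family used to define $\rho$.
Neither this line bundle nor the Todd classes affect components of cohomological degree one.
So the $H^1(C)$-component of $P^C_*$ is given by the restriction of $\rho$ to $H_1(C, \bC)$.

The topological K-theory of $C$ is torsion-free, so the K\"unneth formula gives $L(C \times X) = L(C) \otimes L(X)$.
The odd part of $L(C)$ is $H^1(C, \bZ)$. Since $P^C_*$ preserves lattices, its $H^1(C)$-component maps $L(\cC)$ into $H^1(C, \bZ) \otimes L(\cC)$.
Hence $\rho(u)$ preserves $L(\cC)$ for every integral $u$.

Conversely, suppose $\rho(u)$ preserves $L(\cC)$. By Lemma~\ref{lemma-clifford} and what we just proved, so does the scalar $Q(u,w)$ for every integral $w$.
Thus $Q(u,w) \in \bZ$ for all such $w$, and $u$ is integral because $Q$ is unimodular.
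\end{proof}

Now let $\psi \colon L(\cC) \to L(\cC')$ be as in the theorem. Its complexification commutes with complex conjugation,
so it conjugates $W$ onto the corresponding space for $\cC'$. By Lemma~\ref{lemma-integral} it induces an isomorphism
\[
H_1(G_{\cC}, \bZ) \xrightarrow{\sim} H_1(G_{\cC'}, \bZ).
\]
After complexification this carries $T_0G_{\cC}$ to $T_0G_{\cC'}$, so it comes from an isomorphism $f$ of abelian varieties.
By Lemma~\ref{lemma-clifford} it preserves $Q$, so $(f \times f)^*\cL_{\cC'} \cong \cL_{\cC}$.
Theorem~\ref{theorem-main} gives an equivalence $\cC \simeq \cC'$. \qed

\begin{thebibliography}{GLO01}

\bibitem[Abu26]{Abu26}
R.~Abuaf, \emph{Derived invariance of holomorphic two-forms and homological motives of stably holomorphically symplectic varieties}, arXiv:2611.11708.

\bibitem[AT14]{AT14}
N.~Addington and R.~Thomas, \emph{Hodge theory and derived categories of cubic fourfolds}, Duke Math. J. \textbf{163} (2014).

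\bibitem[BPPZ]{BPPZ}
A.~Bayer, A.~Perry, L.~Pertusi, and X.~Zhao, \emph{Noncommutative abelian surfaces and Kummer type hyperk\"ahler varieties}, preprint.

\bibitem[BL04]{BL04}
C.~Birkenhake and H.~Lange, \emph{Complex abelian varieties}, second edition, Springer, 2004.

\bibitem[C\u{a}l00]{Cal00}
A.~C\u{a}ld\u{a}raru, \emph{Derived categories of twisted sheaves on Calabi--Yau manifolds}, Ph.D. thesis, Cornell University, 2000.

\bibitem[GLO01]{GLO01}
V.~Golyshev, V.~Lunts, and D.~Orlov, \emph{Mirror symmetry for abelian varieties}, J. Algebraic Geom. \textbf{10} (2001).

\bibitem[Huy17]{Huy17}
D.~Huybrechts, \emph{The K3 category of a cubic fourfold}, Compos. Math. \textbf{153} (2017).

\bibitem[Kuz19]{Kuz19}
A.~Kuznetsov, \emph{Calabi--Yau and fractional Calabi--Yau categories}, J. Reine Angew. Math. \textbf{753} (2019).

\bibitem[MS09]{MS09}
E.~Macr\`i and P.~Stellari, \emph{Infinitesimal derived Torelli theorem for K3 surfaces}, with an appendix by S.~Mehrotra, Int. Math. Res. Not. (2009).

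\bibitem[MS19]{MS19}
E.~Macr\`i and P.~Stellari, \emph{Lectures on non-commutative K3 surfaces, Bridgeland stability, and moduli spaces}, in Birational geometry of hypersurfaces, Springer, 2019.

\bibitem[Muk81]{Muk81}
S.~Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. \textbf{81} (1981).

\bibitem[Orl02]{Orl02}
D.~Orlov, \emph{Derived categories of coherent sheaves on abelian varieties and equivalences between them}, Izv. Math. \textbf{66} (2002).

\bibitem[Per19]{Per19}
A.~Perry, \emph{Noncommutative homological projective duality}, Adv. Math. \textbf{350} (2019).

\bibitem[Per22]{Per22}
A.~Perry, \emph{The integral Hodge conjecture for two-dimensional Calabi--Yau categories}, Compos. Math. \textbf{158} (2022).

\bibitem[Pol96]{Pol96}
A.~Polishchuk, \emph{Symplectic biextensions and a generalization of the Fourier--Mukai transform}, Math. Res. Lett. \textbf{3} (1996).

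\bibitem[Rou11]{Rou11}
R.~Rouquier, \emph{Automorphismes, graduations et cat\'egories triangul\'ees}, J. Inst. Math. Jussieu \textbf{10} (2011).

\bibitem[TV07]{TV07}
B.~To\"en and M.~Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ecole Norm. Sup. \textbf{40} (2007).

\end{thebibliography}

\end{document}
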